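\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\La}{\Lambda}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fR}{\mathfrak R}
\newcommand{\bD}{\mathbf D}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\RigM}{\mathbf{RigM}_{\et}}
\newcommand{\RigDA}{\mathbf{RigDA}_{\et}^{\A^1}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Sm}{Sm}
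\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator*{\colim}{colim}

\title{Rigidity for rigid analytic motives at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an analytic space over a perfectoid field of mixed characteristic $(0,p)$. We determine the category of overconvergent \'etale motives over $S$ with coefficients in $\Z/p^n$, where the contractibility of the ball is replaced by the usual formula for the cohomology of the projective line. It is equivalent to a category of Frobenius modules on the small \'etale site of $S$. For $n=1$ these are the complexes of almost $\cO^+/p$-modules $V$ with an isomorphism $\varphi^*V\cong V$. We deduce a $p$-adic realization functor, a primitive comparison theorem for every such cohomology theory, and a motivic tilting equivalence with $p$-torsion coefficients.
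\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Rigidity Theorems describe motives with torsion coefficients in terms of the small \'etale site of the base. The principle goes back to Suslin and Voevodsky \cite{SV}, and its motivic form over schemes is due to Ayoub \cite{Ayo14} and to Cisinski and D\'eglise \cite{CD16}. Bambozzi and Vezzani \cite{BV} proved it for the rigid analytic motives of \cite{Ayo15}. They deduced an $\ell$-adic realization and extended the tilting equivalence of \cite{Vez} to $\Z[1/p]$-coefficients. Much more general bases are allowed in \cite{AGV} and \cite{Sch24}. In all these analytic statements, motives are identified with \'etale sheaves provided that the torsion is prime to the residue characteristic $p$.

This paper is about the remaining prime, the one that matters in $p$-adic Hodge theory. Two things go wrong there. First, once the unit ball is contracted, all $p$-torsion \'etale motives vanish, because they already do over the residue field. So the definition has to change. One can contract only the affine line, as Dahlhausen and Yaylali do \cite{DY}. One can also follow Annala and Iwasa \cite{AI} and keep nothing but a projective bundle formula. Second, after either change, not every motive comes from an \'etale sheaf on the base. The open disc is a counterexample (Proposition \ref{prop:disc}; this contradicts a statement in \cite{DY}, see Remark \ref{rmk:DY}).

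We take the weaker definition. Let $K$ be a perfectoid field of characteristic $0$, let $S$ be an analytic space over $K$, and put $\La=\Z/p^n$. We write $\RigM(S,\La)$ for the category of complexes $F$ of \'etale sheaves of $\La$-modules on smooth Berkovich spaces over $S$ such that
\[
F(Y)\oplus F(-1)(Y)[-2]\xrightarrow{\ \sim\ }F(\PP^1_Y)
\]
for all $Y$. No further axiom is imposed. Our main result is that this category is nevertheless described by semilinear algebra on the small site.

\begin{thm*}[\ref{thm:main}]
Let $S$ be a good, separated, strictly $K$-analytic space. There is a canonical equivalence of symmetric monoidal $\infty$-categories
\[
\fR\colon\RigM(S,\Z/p^n)\xrightarrow{\ \sim\ }\bD^\varphi(S_{\et},\Z/p^n),
\]
where the target is the category of torsion almost $W_n(\cO^{\flat+})$-modules on $S_{\et}$ with a Frobenius-semilinear automorphism. For $n=1$ it is the category of pairs
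\[
V\in\bD(S_{\et},\cO^+/p)^a,\qquad \varphi^*V\xrightarrow{\ \sim\ }V.
\]
\end{thm*}

The left-hand side makes no reference to $\cO^+$, to Frobenius or to almost mathematics. The right-hand side is the overconvergent, discrete counterpart of the category of $\varphi$-modules which Mann introduced in order to have six operations modulo $p$ \cite{Man}. The theorem thus shows that these coefficients are forced by the cohomology of $\PP^1$. It also classifies the $p$-torsion cohomology theories which satisfy \'etale descent and the formula above: each is given by the Frobenius invariants of $W_n(\cO^{\flat+})$-cohomology with coefficients in a unique $V$.

We give three applications.
\begin{enumerate}
\item The theorem also computes the stable category of overconvergent $\A^1$-invariant motives modulo $p^n$. This gives a $p$-adic realization functor.
\item Motives of smooth proper spaces, algebraic or not, are Artin. Hence Scholze's primitive comparison theorem holds with $\cO^+/p$ replaced by any motive.
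\item The category $\RigM(K,\Z/p^n)$ depends only on the tilt $K^\flat$.
\end{enumerate}
There are two restrictions. The ground field is assumed to be perfectoid, and our smooth spaces have no boundary, so that all theories are overconvergent. The proof uses the second restriction in an essential way.

The proof does not use algebraic Rigidity or the results of \cite{Man}, but it borrows several ideas. Modules over a theory with a K\"unneth formula are treated as in \cite{CD12}. The duality needed there is replaced by a Cauchy formula, which says that relatively compact inclusions are of trace class. This follows the use of such maps by Clausen and Scholze (see \cite{Sch24}) and the diagonal arguments of \cite{Zav,LRZ}. The blow-up in Lemma \ref{lem:residue} is a simple instance of the constructions of \cite{AHI,Tan}. Our solution functor is modelled on those of \cite{BL,Man}, and the computation on the circle is the one of Faltings and Scholze \cite{Sch13}.

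Section \ref{sec:def} introduces the two categories. In Section \ref{sec:rig} we prove the Cauchy formula, then that $\fR$ is fully faithful, and finally that it is essentially surjective. The applications are in Section \ref{sec:app}.

\section{Non-Archimedean motives and Frobenius modules}\label{sec:def}

We use the following conventions.
\begin{itemize}
\item $K$ is a perfectoid field of characteristic $0$ and residue characteristic $p$, and $\La=\Z/p^n$. Derived categories are unbounded and are regarded as $\infty$-categories. All functors and tensor products are derived.
\item An \emph{analytic space} is a separated strictly $K$-analytic space in the sense of \cite{Ber}. It has an associated adic space \cite[\S 8.3]{Hub}. The base $S$ is \emph{good}: every point has an affinoid neighbourhood.
\item \emph{\'Etale} and \emph{smooth} have the meaning of \cite{Ber}. Thus an \'etale map is, locally on the source, finite \'etale over an open subset of the target. A smooth $S$-space is locally \'etale over some $\A^d_S$.
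\item $\Sm_S$ is the site of smooth $S$-spaces with the \'etale topology, and $\La(Y)$ is the free sheaf on $Y$. Restriction to the small site is written $\iota_*\colon\bD(\Sm_S,\La)\to\bD(S_{\et},\La)$. It commutes with colimits and tensor products, and its left adjoint $\iota^*$ is fully faithful.
\item A \emph{geometric point} $\bar y$ of $Y$ is a point $y$ together with a completed algebraic closure $C(\bar y)$ of its residue field. Stalks at geometric points form a conservative family.
\item For a perfectoid field $L\supset K$ we put $A_L=W_n(\cO_{L^\flat})$, with Frobenius $\varphi$, and $A=A_K$. We let $\varpi\in A$ be the Teichm\"uller lift of an element of absolute value $|p|$, and $\fm=\bigcup_k\varpi^{1/p^k}A$. The word \emph{almost} refers to $\fm$.
\end{itemize}

Proper base change fails for $p$-torsion sheaves, but the following weaker statement holds.

\begin{prop}\label{prop:proper}
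Let $P$ be smooth and proper over $K$, let $Y\in\Sm_S$, and let $\pi\colon P\times Y\to Y$ be the projection. On the small \'etale sites, $\pi_*$ commutes with colimits and $\pi_*F\otimes G\cong\pi_*(F\otimes\pi^*G)$.
\end{prop}
\begin{proof}
By \cite[\S\S 5.2--5.3]{Ber}, for torsion sheaves of any order, the stalks of $R^q\pi_*$ are the cohomology groups of the geometric fibres. They vanish for $q>2\dim P$ and commute with filtered colimits. Both claims follow on stalks.
\end{proof}

\begin{defn}
Let $T=\mu_{p^n}[2]$. The projection and the first Chern class of $\cO(1)$ define a map
\begin{equation}\label{eq:pbf}
\La(\PP^1_S)\to\La\oplus T.
\end{equation}
An object $F$ of $\bD(\Sm_S,\La)$ is a \emph{motive} if $\uHom(-,F)$ inverts \eqref{eq:pbf}. Motives form a full subcategory $\RigM(S,\La)$. Its inclusion has a left adjoint $L$, and it is symmetric monoidal for the product $L(F\otimes G)$. We put $M(Y)=L\La(Y)$.
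\end{defn}

Any map of bases $f\colon S'\to S$ induces a monoidal functor $f^*$ on motives. If $f$ is smooth, $f^*$ is the restriction and has a left adjoint $f_\sharp$, which sends $M(Y)$ to $M(Y)$. Proposition \ref{prop:proper} with $P=\PP^1$ gives the following.

\begin{cor}\label{cor:closed}
The subcategory $\RigM(S,\La)$ of $\bD(\Sm_S,\La)$ is closed under colimits, and under $-\otimes\iota^*G$ for every $G\in\bD(S_{\et},\La)$.\qed
\end{cor}

We now turn to the other side of the equivalence. Consider the complex
\[
U=\fib(\fm\to A[1/\varpi])=\fm\otimes_A\fib(A\to A[1/\varpi]).
\]
The map $U\to A$ is $\varphi$-equivariant and induces $U\otimes_AU\cong U$. For an $A$-module $V$ in any of our categories we put $V^u=U\otimes_AV$. We call $V$ \emph{firm torsion} if $V^u\to V$ is invertible. A map is an \emph{almost equivalence}, written $\approx$, if $(-)^u$ inverts it. This means that it is an almost isomorphism modulo $\varpi$. Almost equivalences are stable under colimits and tensor products, and inverting them gives the category of firm torsion modules.

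For an analytic space $Z$, over $K$ or over an extension of $K$, put
\[
\cA(Z)=R\Gamma_v(Z,W_n(\cO^{\flat+})),
\]
the cohomology of the associated diamond \cite{Sch17}. This is a commutative $A$-algebra with a compatible automorphism $\varphi$. Letting $Z$ run through $\Sm_S$ we obtain an algebra $\cA$ in $\bD(\Sm_S,\La)$, and we put $\cA_S=\iota_*\cA$.

\begin{defn}
The category $\bD^\varphi(S_{\et},\La)$ consists of the firm torsion $\cA_S$-modules $V$ in $\bD(S_{\et},\La)$ together with an isomorphism $\varphi^*V\cong V$. It is symmetric monoidal with unit $\cA_S^u$. Similarly, $\RigM^\varphi(S,\La)$ consists of the firm torsion $\cA$-modules $F$ with an isomorphism $\varphi^*F\cong F$ whose underlying complex is a motive. Its product is $L(F\otimes_{\cA}G)$.
\end{defn}

All the input from perfectoid geometry that concerns general spaces is in the next lemma. For a uniform Banach algebra $R$ we write $\cA(R)$ for the value of $\cA$ on the diamond of $(R,R^\circ)$.

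\begin{lemma}\label{lem:perfd}
\begin{enumerate}
\item Let $(Z_i)$ be a cofiltered system of affinoids with a final object $Z_0$, such that each $Z_i\to Z_0$ is a composite of rational embeddings and finite \'etale maps. Let $R$ be the uniform completion of $\colim\cO(Z_i)$. Then $\colim\cA(Z_i)\approx\cA(R)$.
\item Let $C\subset C'$ be complete algebraically closed extensions of $K$, and let $Z$ be a compact analytic space over $C$. Then $\cA(Z)\otimes_{A_C}A_{C'}\approx\cA(Z_{C'})$.
\end{enumerate}
\end{lemma}
\begin{proof}
By d\'evissage we may take $n=1$ and work modulo $\varpi$, that is, with $\cO^+/p$. On an affinoid perfectoid space $\Spa(\widetilde R,\widetilde R^+)$ the cohomology of this sheaf is almost $\widetilde R^\circ/p$ in degree $0$, whatever $\widetilde R^+$ is \cite[Proposition 8.8]{Sch17}. Every affinoid has a pro-finite \'etale torsor, under a profinite group $G$, which is affinoid perfectoid \cite[Lemma 15.3]{Sch17}. The cohomology of the affinoid is then almost $R\Gamma_{\mathrm{cont}}(G,\widetilde R^\circ/p)$.

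For (1), choose such a torsor over $Z_0$. Its pullback to $Z_i$ is affinoid perfectoid, say with ring $\widetilde R_i$. Let $\widetilde R$ be the uniform completion of $\colim\widetilde R_i$. The pullback of the torsor to the limit of the diamonds $Z_i$ is affinoid perfectoid with ring $\widetilde R$. Restricting further to $(R,R^\circ)$ only enlarges $\widetilde R^+$. Since $\colim\widetilde R_i^\circ/p$ is almost $\widetilde R^\circ/p$, the claim follows.

For (2) we may assume by Mayer--Vietoris that $Z$ is affinoid. Then $(\widetilde R\widehat\otimes_CC')^\circ/p$ is almost $\widetilde R^\circ/p\otimes_{\cO_C}\cO_{C'}$ by \cite[Proposition 6.18]{Sch12}, and continuous cochains commute with this flat base change.
\end{proof}

For an analytic space $Z$ over $S$, let $\cA^Z$ be the $\cA$-algebra $Y\mapsto\cA(Y\times_SZ)$ on $\Sm_S$.

\begin{prop}\label{prop:stalk}
Suppose that $Z\to S$ is topologically proper. For every geometric point $\bar y$ of a space $Y\in\Sm_S$ we have
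\[
(\cA^Z)_{\bar y}\approx\cA(Z_{C(\bar y)}),\qquad\text{and in particular}\qquad\cA_{\bar y}\approx A_{C(\bar y)}.
\]
Moreover $\iota^*\iota_*\cA^Z\otimes_{\iota^*\cA_S}\cA\approx\cA^Z$.
\end{prop}
\begin{proof}
Fix an affinoid neighbourhood $V_0$ of $y$. The stalk is the colimit of $\cA(V\times_SZ)$, where $V$ runs through the pointed finite \'etale covers of rational neighbourhoods of $y$ in $V_0$. The uniform completion of $\colim\cO(V)$ is $C(\bar y)$. Cover $V_0\times_SZ$ by finitely many affinoids and apply Lemma \ref{lem:perfd}(1) to them and to their intersections. This gives the first claim. On stalks, the last claim is now Lemma \ref{lem:perfd}(2).
\end{proof}

This justifies the description given in the introduction, which we will not need afterwards.

\begin{prop}
The category $\bD^\varphi(S_{\et},\F_p)$ is equivalent to the category of pairs $(V,\varphi^*V\cong V)$ with $V$ in the almost derived category $\bD(S_{\et},\cO^+/p)^a$.
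\end{prop}
\begin{proof}
Torsion modules are equivalent to $\varpi$-complete modules. These are equivalent to compatible systems $(V_k)_{k\ge0}$ of modules over the $\cA_S/\varpi^{p^k}$. Indeed, $V_k/\varpi$ is an extension of $V_0$ by $V_0[1]$, and the transition maps vanish on $V_0[1]$, so $(\lim V_k)/\varpi\cong V_0$. The map $\cO^+/p\to\cA_S/\varpi$ is an almost isomorphism by Proposition \ref{prop:stalk}. Frobenius identifies the tower of the $\cA_S/\varpi^{p^k}$ with the tower of copies of $\cA_S/\varpi$ along $\varphi$. So firm torsion $\cA_S$-modules form the limit of $\bD(S_{\et},\cO^+/p)^a$ along $\varphi^*$. After taking fixed points of $\varphi^*$, the tower becomes constant.
\end{proof}

An $A$-module with an isomorphism $\varphi^*V\cong V$ is a left module over the skew ring $B=A[\varphi^{\pm1}]$. For a $B$-module $V$ in any of our categories we define its \emph{solutions} by
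\[
\Sol(V)=\Hom_B(U,V).
\]
As $U$ is idempotent over $A$, the functor $\Sol$ inverts almost equivalences.

\begin{lemma}\label{lem:sol}
\begin{enumerate}
\item $U$ is a finite complex of finite free $B$-modules. Hence $\Sol$ commutes with all exact $\La$-linear functors.
\item If $C$ is complete and algebraically closed, then $\La\cong\Sol(A_C)$.
\item If $W$ is a firm torsion complex of $A$-modules, then $\Sol(B\otimes_AW)\cong W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b=\varphi-\varpi^{p-1}$ and $b'=\varpi^{p-1}\varphi-1$. We have exact sequences
\[
0\to B\xrightarrow{\cdot b}B\xrightarrow{1\mapsto\varpi}\fm\to0,\qquad
0\to B\xrightarrow{\cdot b'}B\xrightarrow{1\mapsto\varpi^{-1}}A[1/\varpi]\to0.
\]
They are the telescopes which present $\fm$ as $\bigcup_{k\in\Z}\varpi^{p^k}A$ and $A[1/\varpi]$ as $\bigcup_{k\in\Z}\varpi^{-p^k}A$. This proves (1), and gives a triangle
\[
\fib(b'\colon V\to V)\to\fib(b\colon V\to V)\to\Sol(V).
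\]
On $A_C$ the operator $b'$ is bijective by completeness. The operator $b$ is surjective with kernel $\La\varpi$, as one checks for $n=1$. This is (2).

On $B\otimes_AW=\bigoplus_k\varphi^k\otimes W$ we have
\begin{align*}
b(\varphi^k\otimes w)&=\varphi^{k+1}\otimes w-\varphi^k\otimes\varpi^{(p-1)/p^k}w,\\
b'(\varphi^k\otimes w)&=\varphi^{k+1}\otimes\varpi^{(p-1)/p^{k+1}}w-\varphi^k\otimes w.
\end{align*}
These are telescopes again. The cofibre of $b$ is a colimit for $k\to-\infty$, namely $W[1/\varpi]=0$. The cofibre of $b'$ is a colimit for $k\to+\infty$, namely $\fm\otimes_AW=W$. This is (3).
\end{proof}

\begin{cor}\label{cor:unit}
The complex $\cA^u$ is a motive, and $\La\cong\Sol(\cA^u)$. The functor $\iota^*$ embeds $\bD(S_{\et},\La)$ fully faithfully into $\RigM(S,\La)$.
\end{cor}
\begin{proof}
By Propositions \ref{prop:proper} and \ref{prop:stalk}, the first claim says that $R\Gamma(\PP^1_C,\La)\otimes A_C\approx\cA(\PP^1_C)$. This is the case $X=\PP^1_C$ of \cite[Theorem 5.1]{Sch13}. That theorem states that for $X$ smooth and proper over $C$, the complex $R\Gamma(X,\F_p)$ is perfect and $R\Gamma(X,\F_p)\otimes\cO_C/p\to R\Gamma(X,\cO^+/p)$ is an almost isomorphism. The second claim follows on stalks from Lemma \ref{lem:sol}(2). So $\La$ is a motive, and we conclude by Corollary \ref{cor:closed}.
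\end{proof}

The objects in the image of $\iota^*$ are called \emph{Artin motives}.

\section{The Rigidity Theorem}\label{sec:rig}

We compare the two categories through the symmetric monoidal functors
\[
\RigM(S,\La)\xrightarrow{\ \alpha\ }\RigM^\varphi(S,\La)\xleftarrow{\ \beta\ }\bD^\varphi(S_{\et},\La),
\]
\[
\alpha(F)=L(F\otimes\cA^u),\qquad\beta(V)=\iota^*V\otimes_{\iota^*\cA_S}\cA^u.
\]
No localization is needed in $\beta$. By the bar construction, $\beta(V)$ is a colimit of objects $\iota^*G\otimes\cA^u$, so it is a motive by Corollaries \ref{cor:closed} and \ref{cor:unit}. The right adjoint of $\alpha$ is $\Sol$, and the right adjoint of $\beta$ is $\iota_*$.

\begin{thm}\label{thm:main}
The functors $\alpha$ and $\beta$ are equivalences. Hence
\[
\fR=\iota_*\circ\alpha\colon\RigM(S,\La)\to\bD^\varphi(S_{\et},\La)
\]
is a symmetric monoidal equivalence, with inverse $\Sol\circ\beta$. It sends the Artin motive $\iota^*G$ to $G\otimes\cA^u_S$.
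\end{thm}

The last assertion holds because $\alpha(\iota^*G)=\beta(G\otimes\cA_S^u)$. The proof of the rest takes up this section.

\subsection{The Cauchy formula}

In this subsection all tensor products are taken in $\RigM$. For a closed subset $Z$ of a smooth space $X$, let $M(X|Z)$ be the cofibre of $M(X\smallsetminus Z)\to M(X)$. The diagonal induces
\[
\delta\colon M(X|Z)\to M(X|Z)\otimes M(X).
\]
The object $M(X|Z)$ does not change if $X$ is replaced by an open neighbourhood of $Z$. If $Z$ is an analytic subspace, it also does not change under an \'etale map which is an isomorphism over $Z$. Both facts are checked on stalks in $X_{\et}$. An effective Cartier divisor $D$ has a class $\cl(D)\colon M(X|D)\to T$, given by the Kummer sequence. It refines $c_1(\cO(D))$ and is compatible with pullback of divisors. Finally, let $[\PP^1]\colon T\to M(\PP^1_S)$ be the inclusion of the second summand of \eqref{eq:pbf}.

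The next lemma says that the residue of $f(t)\,dt/t$ is $f(0)$.

\begin{lemma}\label{lem:residue}
Let $X\to\A^1_S$ be \'etale, and suppose that the preimage of the zero section is a section $\sigma\colon S\to X$. Then the composite
\[
T\xrightarrow{[\PP^1]}M(\PP^1_S|0)\cong M(X|\sigma)\xrightarrow{\delta}M(X|\sigma)\otimes M(X)\xrightarrow{\cl(\sigma)\otimes1}T\otimes M(X)
\]
is equal to $1\otimes\sigma$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the blow-up of $\PP^2_S$ at the origin of $\A^2_S$, whose coordinates we call $t,u$. Let $E$ be the exceptional divisor. The projection $q\colon\Sigma\to\PP^1_S$ is a $\PP^1$-bundle with section $E$. Let $\ell_0,\ell_1\colon\PP^1_S\to\Sigma$ be the fibres given by the lines $t=0$ and $u=0$, parametrized by $u$ and $t$.

Over the two standard charts of $\PP^1_S$, the pair $(\Sigma,\cO(E))$ is the trivial bundle with its $\cO(1)$. So \eqref{eq:pbf} and Mayer--Vietoris show that the classes $1$, $c_1(\cO(E))$, $c_1(q^*\cO(1))$ and the product of the last two define an isomorphism $M(\Sigma)\cong(\La\oplus T)^{\otimes2}$. These four classes have the same pullbacks along $\ell_0$ and $\ell_1$. Hence $M(\ell_0)=M(\ell_1)$.

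Let $\Sigma^\circ\subset\Sigma$ be the preimage of $\A^2_S$, and let $\Sigma'=\Sigma^\circ\times_{t,\A^1_S}X$. The map $\Sigma'\to\Sigma^\circ$ is \'etale, and is an isomorphism over $t^{-1}(0)\supset E$. So we can define
\[
\Psi\colon M(\Sigma)\to M(\Sigma|E)\cong M(\Sigma'|E)\xrightarrow{\delta}M(\Sigma'|E)\otimes M(\Sigma')\xrightarrow{\cl(E)\otimes\mathrm{pr}}T\otimes M(X).
\]
The pullback of $(\Sigma',E)$ along $\ell_1$ is $(X,\sigma)$, so $\Psi\ell_1[\PP^1]$ is the composite of the statement. The pullback along $\ell_0$ is $(\A^1_S,0)$, on which $\mathrm{pr}$ is constant with value $\sigma$. So $\Psi\ell_0[\PP^1]=1\otimes\sigma$.
\end{proof}

Now let $V\subset\A^1_S$ be open and let $g\colon X\to V$ be finite \'etale. Let $Z_0\subset V$ be compact, put $Z=g^{-1}(Z_0)$, and let $X_1$ be an open subset of $X$ contained in $Z$. The unit $\La\to g_*\La=g_!\La$ on $V_{\et}$ induces a transfer $M(V|Z_0)\to M(X|Z)$. We obtain a fundamental class
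\[
[X]\colon T\xrightarrow{[\PP^1]}M(\PP^1_S|Z_0)\cong M(V|Z_0)\to M(X|Z).
\]
The diagonal $\Delta\subset X_1\times_SX$ is a Cartier divisor contained in $X_1\times_SZ$. Its class is a pairing
\[
\kappa\colon M(X_1)\otimes M(X|Z)\to M(X_1\times_SX|\Delta)\to T.
\]

\begin{prop}[Cauchy formula]\label{prop:cauchy}
The composite
\[
M(X_1)\otimes T\xrightarrow{1\otimes\delta[X]}M(X_1)\otimes M(X|Z)\otimes M(X)\xrightarrow{\kappa\otimes1}T\otimes M(X)
\]
is the twist by $T$ of the map induced by the inclusion $X_1\subset X$.
\end{prop}
\begin{proof}
Pull back along $f\colon X_1\to S$, and put $X'=X_1\times_SX$. In $\RigM(X_1,\La)$ consider
\[
T\xrightarrow{f^*[X]}M(X'|X_1\times_SZ)\to M(X'|\Delta)\xrightarrow{(\cl(\Delta)\otimes1)\delta}T\otimes M(X').
\]
Our composite is obtained from this one by applying $f_\sharp$ and projecting $X'$ to $X$. So it is enough to show that this one is $1\otimes\Delta$.

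After a translation of $\A^1_{X_1}$, the section $\Delta$ lies over the zero section. It is open and closed in $g^{-1}(0)$. Let $X''\subset X'$ be the complement of $g^{-1}(0)\smallsetminus\Delta$. Over the zero section, the unit $\La\to g_*\La$ followed by the projection to the summand belonging to $\Delta$ is the identity. So the first two arrows compose to $T\to M(\PP^1_{X_1}|0)\cong M(X''|\Delta)$. We conclude by Lemma \ref{lem:residue} applied to $X''$.
\end{proof}

\subsection{The Embedding Theorem}

We first show that the analogue of classical Rigidity holds for $\cA$-modules.

\begin{prop}\label{prop:beta}
The functor $\beta$ is an equivalence.
\end{prop}
\begin{proof}
As $\iota_*$ commutes with colimits and tensor products, we have $\iota_*\beta\cong\mathrm{id}$. It remains to show that an object $F$ of $\RigM^\varphi(S,\La)$ with $\iota_*F=0$ is zero.

\emph{Step 1.} It is enough to prove that $F$ vanishes on the small \'etale site of $\A^1_S$. Applying this over the bases $\A^d_S$, we then find by induction that $F$ vanishes on the small site of every $\A^d_S$. Since smooth spaces are locally \'etale over these, $F=0$.

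So let $X$ be \'etale over $\A^1_S$, let $a\in H^i(X,F)$ and let $x\in X$. We must show that $a$ vanishes near $x$. After shrinking $X$, we are in the situation of Proposition \ref{prop:cauchy} with $x\in X_1$. Choose an affinoid neighbourhood $Q\subset X_1$ of $x$, and let $X_0$ be its interior.

\emph{Step 2.} Put $\La^{X_1}=\uHom(M(X_1),\La)$. The pairing $\kappa$ gives a map $M(X|Z)\otimes T^{-1}\to\La^{X_1}$. Composing $\delta[X]$ with this map and with $a\colon M(X)\to F[i]$, we obtain a class
\[
\tilde a\in H^i(S,L(\La^{X_1}\otimes F)).
\]
The Cauchy formula says that the evaluation map $L(\La^{X_1}\otimes F)\to\uHom(M(X_1),F)$ sends $\tilde a$ to $a|_{X_1}$.

\emph{Step 3.} Since $F$ is an $\cA$-module and $X_0\subset Q\subset X_1$, evaluation followed by restriction to $X_0$ factors as
\[
\La^{X_1}\otimes F\to\cA^Q\otimes_{\cA}F\to\uHom(M(X_0),F).
\]
As $F$ is firm torsion, Proposition \ref{prop:stalk} identifies the middle term with
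\[
F'=\iota^*\iota_*\cA^Q\otimes_{\iota^*\cA_S}F.
\]
This is a motive by Corollary \ref{cor:closed}, so the factorization extends to $L(\La^{X_1}\otimes F)$. Hence $a|_{X_0}$ comes from $H^i(S,F')$. But $\iota_*F'=\iota_*\cA^Q\otimes_{\cA_S}\iota_*F=0$, so $a|_{X_0}=0$.
\end{proof}

\begin{thm}[Embedding Theorem]\label{thm:emb}
The functors $\alpha$ and $\fR$ are fully faithful.
\end{thm}
\begin{proof}
Let $F$ be a motive. By Lemma \ref{lem:sol}(1), $\Sol$ commutes with $L(F\otimes-)$. So the unit $F\to\Sol(\alpha F)$ is obtained by applying $L(F\otimes-)$ to $\La\to\Sol(\cA^u)$, which is invertible by Corollary \ref{cor:unit}. The claim for $\fR$ follows by Proposition \ref{prop:beta}.
\end{proof}

\subsection{The proof of Rigidity}

It remains to see that a non-zero Frobenius module has non-zero solutions over some smooth space. We find them near the unit circle $\TT=\{|x|=1\}\subset\PP^1$. Let $\pi\colon\PP^1_S\to S$ be the projection, and let $\La_\TT$ be the constant sheaf on the closed subset $\TT_S$, extended by zero. For $F\in\bD(\Sm_S,\La)$ put
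\[
\Gamma_\TT(F)=\pi_*(F|_{\PP^1_S}\otimes\La_\TT)\in\bD(S_{\et},\La).
\]
By Proposition \ref{prop:proper}, this functor commutes with colimits and $\Gamma_\TT(\iota^*G\otimes F)\cong G\otimes\Gamma_\TT(F)$.

Fix a geometric point $\bar s$ of $S$ and write $C=C(\bar s)$. Let $\epsilon\in\cO_{C^\flat}$ be given by a compatible system of primitive $p^k$-th roots of unity, and put $\mu=[\epsilon]-1\in A_C$.

\begin{prop}\label{prop:circle}
For $V\in\bD^\varphi(S_{\et},\La)$, the complex $\fib(\mu\colon V_{\bar s}\to V_{\bar s})$ is a direct summand of $\Gamma_\TT(\Sol\beta V)_{\bar s}$.
\end{prop}
\begin{proof}
Since $\cA_{\bar s}\approx A_C$, we may regard $V_{\bar s}$ as a firm torsion module over $B_C=A_C[\varphi^{\pm1}]$.

\emph{Step 1.} Let $j_r$ be the inclusion of the open annulus $r^{-1}<|x|<r$. On stalks one sees that $F\otimes\La_\TT\cong\colim_{r\downarrow1}j_{r*}j_r^*F$. Open and closed annuli are mutually cofinal. Hence $\Gamma_\TT(\cA)\cong\colim_r\iota_*\cA^{Z_r}$, where $Z_r$ is the closed annulus over $S$ and $r\in|K^\times|$. By Proposition \ref{prop:stalk} and Lemma \ref{lem:perfd}(1) we get $\Gamma_\TT(\cA)_{\bar s}\approx\cA(\TT_C)$. The functor $\Gamma_\TT$ commutes with $\Sol$ and with the bar construction defining $\beta$. Therefore
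\begin{equation}\label{eq:circle}
\Gamma_\TT(\Sol\beta V)_{\bar s}\cong\Sol\bigl(V_{\bar s}\otimes_{A_C}\cA(\TT_C)\bigr).
\end{equation}

\emph{Step 2.} Extracting all $p$-power roots of the coordinate gives an affinoid perfectoid $\Z_p$-torsor over $\TT_C$. Let $\gamma$ be the generator of its group determined by $\epsilon$. As in \cite[\S 5]{Sch13}, we obtain a $\varphi$-equivariant almost equivalence
\[
\cA(\TT_C)\approx\fib(\gamma-1\colon N\to N),\qquad N=\bigoplus_{i\in\Z[1/p]}A_C\,x^i,
\]
where $\gamma(x^i)=[\epsilon]^ix^i$ and $\varphi(x^i)=x^{pi}$. The module $N$ splits, compatibly with $\gamma$ and $\varphi$, according to the orbits of $p^\Z$ on $\Z[1/p]$. The orbit of $1$ gives the free module $B_C\cdot x$ of rank one, on which $\gamma-1$ is right multiplication by $\mu$. Thus $B_C\otimes_{A_C}\fib(\mu\colon A_C\to A_C)$ is a direct summand of $\fib(\gamma-1)$.

\emph{Step 3.} Put $W=\fib(\mu\colon V_{\bar s}\to V_{\bar s})$. Since $\varphi$ is invertible on $V_{\bar s}$, the tensor product of $V_{\bar s}$ with this summand is the induced module $B_C\otimes_{A_C}W=B\otimes_AW$. Its solutions are $W$ by Lemma \ref{lem:sol}(3). We conclude by \eqref{eq:circle}.
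\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:beta} and Theorem \ref{thm:emb}, we only have to show that the right adjoint of $\alpha$ is conservative. This means that $\Sol\beta V=0$ implies $V=0$. If $\Sol\beta V=0$, then $\mu$ is invertible on each $V_{\bar s}$ by Proposition \ref{prop:circle}. But $\varpi$ divides a power of $\mu$, and every cohomology class of $V_{\bar s}$ is killed by a power of $\varpi$. So all stalks of $V$ vanish.
\end{proof}

Away from $p$, Rigidity says that a motive is detected on the base. At $p$, one circle has to be added.

\begin{cor}
A morphism in $\RigM(S,\La)$ is invertible if and only if $\Gamma_\TT$ inverts it.
\end{cor}
\begin{proof}
Write its cone as $\Sol\beta V$ and argue as in the previous proof.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Motives with and without homotopy invariance}

For a ring $R$, let $\RigDA(S,R)$ be obtained from $\bD(\Sm_S,R)$ by contracting the affine line and making the reduced motive of $\PP^1_S$ invertible for the tensor product. This is the overconvergent form of the category studied in \cite{DY}.

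\begin{thm}
In $\RigM(S,\La)$ we have $M(\A^1_S)\cong\La$. There are symmetric monoidal equivalences
\[
\RigDA(S,\La)\cong\RigM(S,\La)\cong\bD^\varphi(S_{\et},\La).
\]
\end{thm}
\begin{proof}
For the first claim we may work over $K$ and then pull back. Let $\DD_r$ be the open disc of radius $r$. Put $r'=r|p|^{-n-1}$ and choose $r''>r'$. We apply Proposition \ref{prop:cauchy} with $X=V=\DD_{r''}$, with $Z$ the closed disc of radius $r'$, and with $X_1=\DD_r$. Up to sign, $\kappa$ is the boundary of the Kummer class of $x-y$ on the locus $|y|<r$, $r'<|x|<r''$. On that locus $1-y/x$ is a $p^n$-th power, so the class equals that of $x$. Hence $\kappa$ factors through $M(\DD_r)\to\La$. By the Cauchy formula, so does $M(\DD_r)\to M(\DD_{r''})$. The reduced motive of $\A^1$ is thus a sequential colimit along zero maps, and it vanishes.

So in $\RigM(S,\La)$ the affine line is contractible and the reduced motive of $\PP^1_S$ is invertible. Conversely, \eqref{eq:pbf} is invertible in the algebraic category $\mathbf{DA}_{\et}(K,\La)$ by \cite[Proposition 4.10]{Ayo14}. By analytification it is invertible in $\RigDA(S,\La)$, as in \cite[Proposition 2.2]{BV}. The two categories therefore have the same universal property \cite{Rob} as symmetric monoidal categories under $\bD(\Sm_S,\La)$.
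\end{proof}

The functors $\alpha$ and $\beta$ commute with extension of scalars from $W_{n+1}$ to $W_n$. We obtain the $p$-adic counterpart of the realization constructed in \cite{BV}.

\begin{cor}
Reduction modulo the powers of $p$ defines a symmetric monoidal functor
\[
\fR_p\colon\RigDA(S,\Z)\to\lim_n\bD^\varphi(S_{\et},\Z/p^n)
\]
which preserves colimits. For $Y\in\Sm_S$, the complex of maps from $\fR_pM(Y)$ to the unit is $\lim_nR\Gamma(Y_{\et},\Z/p^n)$.\qed
\end{cor}

\subsection{Artin motives and primitive comparison}

In this subsection $K$ is algebraically closed and $S$ is the point.

\begin{thm}
Let $X$ be smooth and proper over $K$. Then $M(X)$ is the Artin motive dual to $R\Gamma(X,\La)$. In particular, for every motive $F$,
\[
R\Gamma(X,\La)\otimes F(K)\xrightarrow{\ \sim\ }F(X).
\]
\end{thm}
\begin{proof}
Consider the map $R\Gamma(X,\La)\otimes F\to\uHom(M(X),F)$. Both sides commute with colimits in $F$, by Proposition \ref{prop:proper}. By Theorem \ref{thm:main} we have $F\cong\Sol(V\otimes_A\cA^u)$ for some $V$. So $F$ is built from shifts of $\cA^u$ by colimits, by Lemma \ref{lem:sol}(1). For $F=\cA^u$ the map is invertible on stalks, by Proposition \ref{prop:stalk}, Lemma \ref{lem:perfd}(2) and \cite[Theorem 5.1]{Sch13}. Hence it is always invertible. Since $R\Gamma(X,\La)$ is perfect, the Yoneda lemma identifies $M(X)$ with its dual.
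\end{proof}

Properness cannot be dropped.

\begin{prop}\label{prop:disc}
For $\La=\F_p$, the motive of the open unit disc $\DD$ is not Artin.
\end{prop}
\begin{proof}
Suppose that $M(\DD)=\iota^*G$. Then $R\Gamma(\DD,\F_p)$ is dual to $G$, and $R\Gamma(\DD^2,\F_p)$ is dual to $G\otimes G$. As $\DD$ is connected, a class in $H^1(\DD^2,\F_p)$ is therefore determined by its restrictions to the two axes. The Kummer class of $1+xy$ vanishes on both axes. It is not zero, because the binomial series for $(1+xy)^{1/p}$ does not converge on $\DD^2$.
\end{proof}

\begin{rmk}\label{rmk:DY}
The introduction of \cite{DY}, in the version available at the time of writing, states that in characteristic $0$ the functor $\iota^*$ is an equivalence onto $\A^1$-invariant \'etale motives with $\Z/N$-coefficients, for every $N$. Affinoids are allowed as test objects there, but the proof above applies unchanged. It only uses that $\iota^*$ is monoidal and that \'etale cohomology is representable. So that statement cannot hold for $N=p$. This objection does not concern $N$ prime to $p$.
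\end{rmk}

\subsection{The motivic tilting equivalence with $p$-torsion coefficients}

Let $K$ again be any perfectoid field of characteristic $0$.

\begin{thm}
The category $\RigM(K,\Z/p^n)$ is equivalent to the category of firm torsion complexes of $W_n(\cO_{K^\flat})[\varphi^{\pm1}]$-modules. In particular, if $K'$ is another perfectoid field of characteristic $0$, every isomorphism of topological fields $K^\flat\cong K'^\flat$ induces a symmetric monoidal equivalence
\[
\RigM(K,\Z/p^n)\cong\RigM(K',\Z/p^n).
\]
On Artin motives it is the equivalence given by $K_{\et}\cong K^\flat_{\et}\cong K'_{\et}$.
\end{thm}
\begin{proof}
Let $S$ be the point over $K$. Consider the functor $W\mapsto W\otimes_A\cA_S$ from firm torsion $A$-modules to firm torsion $\cA_S$-modules. Its right adjoint $R\Gamma(K_{\et},-)$ commutes with colimits, because $K$ has the same Galois group as $K^\flat$ and hence $p$-cohomological dimension at most $1$. As $A\approx\cA(K)$, the functor is fully faithful.

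Its target is generated by the objects $g_*\La\otimes\cA_S^u$, where $g$ is the map given by a finite extension $L/K$. By almost purity \cite{Sch12}, such an object is isomorphic to $A_L^u\otimes_A\cA_S$. So the functor is an equivalence. We conclude by taking fixed points of $\varphi^*$ and applying Theorem \ref{thm:main}. The last claim holds because the algebra $\cA_S$ on $K_{\et}\cong K^\flat_{\et}$ depends only on $K^\flat$, and $\fR(\iota^*G)=G\otimes\cA_S^u$.
\end{proof}

\end{document}
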